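\documentclass{article}
\usepackage[letterpaper, hmargin=1in, vmargin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
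\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Every Manifold is a Leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every connected smooth manifold is diffeomorphic to a leaf of a smooth foliation of a closed manifold, which answers a question going back to Sondow. In fact, a single foliation of codimension $10p+9$ has all connected $p$-manifolds among its leaves. The proof has three parts. The first encodes a manifold as a labelling of a lattice by a fixed finite alphabet. The second builds an action of $\R^n$ on a closed manifold whose orbits store all such labellings. The third restricts this action to a transversal, which turns the stored labellings into leaves, and closes up the result using Thurston's $h$-principle.
\end{abstract}

\section*{Introduction}

\subsection*{Background}

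In 1975, Sondow~\cite{Sondow} asked which manifolds can occur as leaves of foliations. Any manifold $L$ is a leaf of $L\times\R$, so the problem is only interesting when the ambient manifold is compact:
\begin{quote}
\emph{Is every connected manifold diffeomorphic to a leaf of a foliation of a closed manifold?}
\end{quote}

Most of the work on this question concerns codimension one. Cantwell and Conlon~\cite{CC} showed that every surface is a leaf. In dimension three and higher, Ghys~\cite{Ghys} and Inaba, Nishimori, Takamura and Tsuchiya~\cite{INTT} found manifolds which are not leaves of any codimension one foliation of a closed manifold. Later examples are due to Attie and Hurder~\cite{AH}, and to Meni\~no Cot\'on and Schweitzer~\cite{MS}, whose examples are exotic smooth $4$-manifolds. These arguments depend on the transversals being one dimensional.

In higher codimension, the known obstructions are metric. A leaf of a compact foliated manifold has a preferred quasi-isometry type. Attie and Hurder~\cite{AH} and Zeghib~\cite{Zeghib} gave Riemannian manifolds of bounded geometry whose quasi-isometry type does not occur in any codimension. This does not rule out the underlying smooth manifolds.

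The closest positive result is due to \'Alvarez L\'opez and Barral Lij\'o~\cite{AB}. They proved that every connected Riemannian manifold of bounded geometry is isometric to a leaf of a compact foliated \emph{space}. The transversals of such a space need not be manifolds, and the examples just mentioned show that in general it cannot be replaced by a smooth foliated manifold. To our knowledge, the question above has remained open: no manifold was known to be excluded in all codimensions, and there was no construction which applied to all manifolds.

Our approach has a parallel in Villatoro's thesis~\cite{V}. There, the symplectic groupoid of a stable b-symplectic manifold is restricted to a complete transversal, an operation which preserves the associated stack. The result is recorded in a combinatorial object called a \emph{discrete presentation}, and global objects are recovered from such data by gluing local models. It is also observed in~\cite{V} that the stack retains little of the geometry of the leaves.

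We proceed in the opposite direction, and this loss of information works in our favor. Since restriction to a transversal changes the leaves but not the transverse geometry, the two can be constructed separately. We first build a groupoid whose orbit space stores the discrete presentations of all manifolds, using orbits which are just copies of $\R^n$. We then choose a transversal which cuts out of each such orbit the manifold whose presentation it stores. What we take from~\cite{V} is the term \emph{discrete presentation}; the classification theorems proved there are not needed.

\subsection*{Contents}

The main result is Theorem~\ref{thm:main}, which says:

\begin{theorem*}
For every $p\geq 1$ there is a closed manifold $M$ with a $C^\infty$ foliation $\F$, of dimension $p$ and codimension $10p+9$, such that every connected $p$-manifold is diffeomorphic to a leaf of $\F$. The leaf can be taken to be embedded and to have trivial holonomy.
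\end{theorem*}

Note that $(M,\F)$ depends only on $p$. No assumption is made on the orientability, the ends, the fundamental group or the smooth structure of the manifold being realized.

Section~\ref{sec:transversals} collects what we need about foliations, and Section~\ref{sec:strategy} outlines the proof. Section~\ref{sec:discrete} constructs discrete presentations of manifolds. Section~\ref{sec:action} constructs the action which stores them. We prove the main theorem in Section~\ref{sec:foliation} and give some applications, including one to Poisson manifolds, in Section~\ref{sec:examples}.

Several classical ideas enter the argument. We describe a submanifold as the preimage of a fixed universal one, as in the Pontryagin--Thom construction. Sequences are stored in Smale's horseshoe~\cite{Smale}. To read a function of $n$ variables from functions of one variable, we adapt the staggering argument from the superposition theorems of Kolmogorov~\cite{Kolmogorov} and Ostrand~\cite{Ostrand}. The one deep theorem that we use is Thurston's $h$-principle~\cite{Thurston}.

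\section{Foliations and transversals}\label{sec:transversals}

Manifolds are smooth, Hausdorff, second countable and without boundary. A \emph{closed} manifold is a compact one, not necessarily connected. Maps and foliations are of class $C^\infty$. A submanifold is \emph{properly embedded} if it is a closed subset. We write $\N=\{0,1,2,\dots\}$.

\subsection{Restriction to a transversal}

Suppose $\R^n$ acts locally freely on a manifold $P$, and let $V\subset P$ be a submanifold which is transverse to the orbits. We allow $V$ to meet the orbits in sets of positive dimension. The connected components of these intersections are the leaves of a foliation $\F_V$ of $V$, whose codimension is $\dim P-n$.

In the language of~\cite[Chapter 2]{V}, let $\G=\R^n\ltimes P$ be the action groupoid. The restriction $\G|_V$ is weakly equivalent to the restriction of $\G$ to the open set saturating $V$, so these two groupoids present the same stack. The following lemma is the concrete form of this fact that we will use.

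\begin{lemma}\label{lem:restriction}
Let $o\colon\R^n\to P$ be an orbit map which is an embedding. Then $o$ sends each connected component of $o^{-1}(V)$ diffeomorphically onto an embedded leaf of $\F_V$ with trivial holonomy.
\end{lemma}

\begin{proof}
Only the holonomy needs an argument. Local submersions defining the orbit foliation restrict to local submersions defining $\F_V$, with the same transition maps. Hence a loop in a leaf of $\F_V$ has the same holonomy in the two foliations. The orbit $o(\R^n)$ is simply connected, so this holonomy is trivial.
\end{proof}

\subsection{Closing up}

The transversal that we construct will not be compact. To repair this we use the relative $h$-principle for foliations of codimension at least two. It is due to Thurston~\cite{Thurston}; see also~\cite{EM,Meigniez}. We only state it for Haefliger structures which are pulled back from a foliation.

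\begin{theorem}[Thurston]\label{thm:thurston}
Let $\F'$ be a foliation of codimension $q\geq 2$ on a manifold $N$, with normal bundle $\nu$. Let $M$ be a closed manifold, $h\colon M\to N$ a smooth map, and $\omega\colon TM\to h^*\nu$ a surjective map of vector bundles. Suppose that, near a closed set $C\subset M$, the map $\omega$ is the composition of $dh$ with the projection $TN\to\nu$. Then $M$ has a foliation of codimension $q$ which coincides with $h^*\F'$ near $C$.
\end{theorem}

\begin{proposition}\label{prop:closing}
Let $\F_V$ be a foliation of dimension $p$ and codimension $q\geq1$ on a manifold $V$, and let $K\subset V$ be compact. There is a closed manifold $M$ with a foliation $\F$ of dimension $p$ and codimension $q+1$ such that every leaf of $\F_V$ contained in $K$ is diffeomorphic to a leaf of $\F$. If the former is embedded and has trivial holonomy, so does the latter.
\end{proposition}

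\begin{proof}
Choose a function $\rho\colon V\to\R$ such that $\rho=1$ near $K$, the set $\{\rho\geq0\}$ is compact, and $0$ is a regular value. Then
\[ D:=\{(x,t)\in V\times\R : t^2=\rho(x)\} \]
is a closed manifold. Fix a metric on $V$. The vector field $\mathbf n:=t\,\partial_t-\frac12\nabla\rho$ is transverse to $D$, and it equals $\partial_t$ near $K\times\{1\}$. Let
\[ M:=D\times\Sph^1,\qquad N:=V\times\Sph^1,\qquad h(x,t,\theta):=(x,\theta), \]
and let $\F'$ be the product of $\F_V$ with the foliation of $\Sph^1$ by points. Its codimension is $q+1\geq2$.

Since $\mathbf n$ is transverse to $D$, the formula
\[ \Phi(u+c\,\partial_\theta):=u+c\,\mathbf n,\qquad u\in TD\subset TV\oplus\R\,\partial_t,\quad c\in\R, \]
defines an isomorphism from $TM$ to the pullback of $TV\oplus\R\,\partial_t$. We identify the target with $h^*TN$ by sending $\partial_t$ to $\partial_\theta$. Near $C:=K\times\{1\}\times\Sph^1$ we have $D=V\times\{1\}$, and therefore $\Phi=dh$. Let $\omega$ be the composition of $\Phi$ with the projection to the normal bundle of $\F'$. By Theorem~\ref{thm:thurston}, there is a foliation $\F$ of $M$ such that $h$ identifies $\F$ with $\F'$ near $C$.

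Now let $L\subset K$ be a leaf of $\F_V$ and fix $\theta$. Then $L':=L\times\{1\}\times\{\theta\}$ is an open subset of a leaf of $\F$. Suppose $z$ is a limit point of $L'$ in the topology of that leaf. Then $z\in C$, so a small plaque through $z$ is a plaque of both foliations. This plaque meets $L'$, so it is contained in $L'$. Hence $L'$ is the whole leaf. The last statement holds because the two foliations agree near $L'$.
\end{proof}

\section{Strategy of the proof}\label{sec:strategy}

From now on we fix $p\geq1$ and set
\[ n:=2p+1. \]
There are three steps.
\begin{enumerate}[Step 1.]
\item We find a vector space $E$, a submanifold $S\subset E$ and a finite set $A\subset E$. Each labelling $a\colon\Z^n\to A$ has a smooth interpolation $G_a\colon\R^n\to E$, and we show that every connected $p$-manifold is a component of some $G_a^{-1}(S)$.
\item We construct an action of $\R^n$ on a closed manifold $P$ and a map $g\colon P\to E$ such that every $G_a$, after a stretching of the coordinates, is the restriction of $g$ to an orbit.
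\item We restrict the action to the part of $g^{-1}(S)$ which is a transversal, and apply Proposition~\ref{prop:closing}.
\end{enumerate}

The stretching in Step 2 calls for a comment. At a fixed resolution, a smooth action on a closed manifold displays at most $\exp(CT)$ different patterns in balls of radius $T$. This kind of entropy bound underlies the obstruction in~\cite{AH}. On the other hand, such a ball has about $\exp(cT^n)$ labellings. We will therefore spread the labels out at an exponential rate. Doing so changes the metric on the leaf drastically, but Step 1 is arranged so that the diffeomorphism type survives.

\section{Discrete presentations}\label{sec:discrete}

This section carries out Step 1. We proceed as follows:
\begin{itemize}
\item in Section~\ref{subsec:staircases} we introduce the stretching operation;
\item in Section~\ref{subsec:flat} we embed any $p$-manifold in $\R^n$ so that it is uniformly close to its tangent spaces;
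\item in Sections~\ref{subsec:alphabets} and~\ref{subsec:existence} we sample such an embedding on the integer lattice.
\end{itemize}

\subsection{Staircases}\label{subsec:staircases}

Fix a smooth function $\lambda\colon\R\to[0,1]$ with $\lambda=0$ on $(-\infty,\frac14]$, with $\lambda=1$ on $[\frac34,\infty)$, and with $\lambda'>0$ in between.

\begin{definition}
A \emph{staircase} is a function of the form
\[ s(t)=\sum_{k\in\N}\lambda(t-t_k),\qquad t_{k+1}\geq t_k+1 . \]
An \emph{exhaustion} of a manifold $Y$ is a smooth function $f\colon Y\to(0,\infty)$ such that $\{f\leq c\}$ is compact for every $c$.
\end{definition}

A staircase increases from $0$ to $\infty$, pausing at each integer value. Its derivative is positive wherever its value is not an integer.

\begin{lemma}\label{lem:collar}
Let $f$ be an exhaustion of $Y$ for which all integers are regular values, and let $s$ be a staircase. Then
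\[ Y_s:=\{(x,t)\in Y\times\R : f(x)=s(t)\} \]
is a submanifold of $Y\times\R$ which is diffeomorphic to $Y$.
\end{lemma}

\begin{proof}
At a point of $Y_s$, either $s'(t)>0$ or $f(x)$ is an integer. In both cases $f(x)-s(t)$ has nonzero differential, so $Y_s$ is a submanifold. The projection $Y_s\to Y$ is a diffeomorphism over the set where $f$ is not an integer.

For each integer $k\geq1$, choose an open interval $J_k\ni k$ of length less than $\frac12$ over which $f$ is a trivial fibration, say $f^{-1}(J_k)\cong N_k\times J_k$. The part of $Y_s$ over $J_k$ is $N_k\times s^{-1}(J_k)$, and the projection to $Y$ is $\mathrm{id}\times s$. On the interval $s^{-1}(J_k)$, replace $s$ by a diffeomorphism onto $J_k$ which agrees with $s$ near both ends. Doing this for every $k$ turns the projection into a diffeomorphism.
\end{proof}

For $x\in\R^n$, let $F_x\subset\R^n$ be the span of the basis vectors $e_j$ for which $x_j\notin\Z$. It is the tangent space at $x$ of the open face of the integer grid containing $x$. We say that a submanifold $Y\subset\R^n$ is \emph{transverse to the grid} if $T_xY+F_x=\R^n$ for every $x\in Y$.

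\begin{lemma}\label{lem:stretch}
Suppose $Y\subset(0,\infty)^n$ is transverse to the grid and each coordinate is an exhaustion of $Y$. Let $s_1,\dots,s_n$ be staircases and put $s(y):=(s_1(y_1),\dots,s_n(y_n))$. Then $s$ is transverse to $Y$, and $s^{-1}(Y)$ is diffeomorphic to $Y$.
\end{lemma}

\begin{proof}
Let $s^{(j)}\colon\R^n\to\R^n$ apply the staircases to the first $j$ coordinates and leave the others unchanged. At a point with image $x$, the image of $ds^{(j)}$ contains $F_x$. Hence $s^{(j)}$ is transverse to $Y$, and $Y_j:=(s^{(j)})^{-1}(Y)$ is a submanifold.

For the same reason, the restriction of $s^{(j-1)}$ to a hyperplane $\{x_j=k\}$ with $k\in\Z$ is transverse to $Y$. This says that the integers are regular values of $x_j$ on $Y_{j-1}$. The function $x_j$ is also an exhaustion of $Y_{j-1}$, because the preimage under $s^{(j-1)}$ of a compact subset of $(0,\infty)^n$ is compact. Finally, $Y_j$ is identified with $(Y_{j-1})_{s_j}$ for this exhaustion. By Lemma~\ref{lem:collar} we get $Y=Y_0\cong Y_1\cong\dots\cong Y_n=s^{-1}(Y)$.
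\end{proof}

\subsection{Flat embeddings}\label{subsec:flat}

If $L\subset\R^n$ is a submanifold and $x\in L$, we write $Q_x$ for the orthogonal projection onto the normal space of $L$ at $x$.

\begin{definition}
A properly embedded submanifold $L\subset\R^n$ is \emph{$\eps$-flat} if
\begin{equation}\label{eq:flat}
\|Q_x-Q_y\|\leq\eps|x-y|\qquad\text{and}\qquad |Q_x(y-x)|\leq\eps|x-y|^2
\end{equation}
for all $x,y\in L$ with $|x-y|\leq1/\eps$.
\end{definition}

\begin{example}\label{ex:compact}
Let $L$ be properly embedded and let $x$ range over a compact subset of $L$. By Taylor's theorem there are $C,\delta>0$ such that \eqref{eq:flat} holds, with $C$ in place of $\eps$, whenever $y\in L$ and $|x-y|\leq\delta$. A dilation by a factor $R$ replaces $C$ by $C/R$ and $\delta$ by $R\delta$. In particular, a large enough dilate of a compact submanifold is $\eps$-flat.
\end{example}

A noncompact manifold needs larger and larger dilations at infinity. We will join them by cones.

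\begin{lemma}\label{lem:flat}
For every $\eps>0$, every $p$-manifold is diffeomorphic to an $\eps$-flat submanifold of $\R^n$, all of whose points satisfy
\begin{equation}\label{eq:cone}
x_j\geq\frac{|x|}{2\sqrt n}\geq2\qquad\text{for } j=1,\dots,n.
\end{equation}
\end{lemma}

\begin{proof}
Let $L$ be a $p$-manifold. It embeds in $\R^{2p}$ by Whitney's theorem~\cite{Whitney}. Hence there is an embedding $\iota\colon L\to\Sph^{n-1}$ into the open set where all coordinates exceed $1/(2\sqrt n)$. Choose an exhaustion $f$ of $L$. After adding a generic positive constant, we can assume that all integers are regular values. For $k\in\N$, let
\[ L^k:=\{\exp(t)\,\iota(x) : x\in L,\ t\in\R,\ f(x)=k+\lambda(t)\}. \]
This is a properly embedded submanifold of $\R^n\setminus\{0\}$. In the region $|x|>\exp(1)$ it coincides with the cone over $\iota(f^{-1}(k+1))$.

We claim that there are $C_k>0$ and $0<\delta_k<1$ such that \eqref{eq:flat} holds, with $C_k$ in place of $\eps$, for all $x,y\in L^k$ with $|x|\geq\exp(-1)$ and $|x-y|\leq\delta_k$. For $|x|\leq\exp(2)$ this follows from compactness, as in Example~\ref{ex:compact}. For larger $|x|$, the points $x$ and $y$ lie on the cone. They are obtained from a pair with $|x|=\exp(2)$ by a dilation with factor greater than one, which only improves the constants.

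Now choose $t_0<t_1<\cdots$ such that $t_0$ is large and
\[ t_{k+1}\geq t_k+3,\qquad C_k\exp(-t_k)\leq\eps,\qquad \delta_k\exp(t_k)\geq1/\eps. \]
Let $s$ be the associated staircase, and set
\[ \widetilde L:=\{\exp(t)\,\iota(x) : f(x)=s(t)\}. \]
By Lemma~\ref{lem:collar}, this is a submanifold diffeomorphic to $L$. It lies in the region $|x|>\exp(t_0)$, so \eqref{eq:cone} holds when $t_0$ is large. In the shell
\[ \exp(t_{k-1}+1)<|x|<\exp(t_{k+1}),\qquad\text{where } t_{-1}:=-\infty, \]
it coincides with $\exp(t_k)L^k$. In particular, it is properly embedded.

Any $x\in\widetilde L$ satisfies $\exp(t_k-1)\leq|x|\leq\exp(t_{k+1}-1)$ for some $k$. If $t_0$ is large in terms of $\eps$, the closed ball of radius $1/\eps$ about $x$ lies in the corresponding shell. So \eqref{eq:flat} follows from the claim and the choice of $t_k$.
\end{proof}

\subsection{Alphabets}\label{subsec:alphabets}

Let $\Sym$ be the space of symmetric $n\times n$ matrices with the operator norm, and let $\Gr\subset\Sym$ be the compact set of orthogonal projections of rank $n-p$. If $\dist(B,\Gr)<\frac12$, then $\frac12$ is not an eigenvalue of $B$ and exactly $n-p$ eigenvalues exceed $\frac12$. The spectral projection $\Pi(B)\in\Gr$ for these eigenvalues depends smoothly on $B$, and $\Pi$ is the identity on $\Gr$. We define
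\begin{align*}
E&:=\R^n\times\Sym,\\
S&:=\{(\xi,B)\in E : \dist(B,\Gr)<\tfrac12,\ \Pi(B)\xi=0\},\\
S_0&:=\{(\xi,B)\in S : \dist(B,\Gr)\leq\tfrac14,\ |\xi|\leq1\}.
\end{align*}
Then $S$ is a submanifold of $E$ of codimension $n-p$, and $S_0$ is a compact subset of $S$.

Next we need a way to interpolate. Let $\psi_1$ be the convolution of $\max(0,1-|t|)$ with an even smooth function of integral one, compactly supported in $(-1,1)$. Put $\psi(x):=\prod_j\psi_1(x_j)$. This function has compact support in $(-2,2)^n$. Linear interpolation and convolution with an even function of integral one both preserve affine functions, so
\begin{equation}\label{eq:affine}
\sum_{v\in\Z^n}\psi(x-v)\,\ell(v)=\ell(x)\qquad\text{for every affine function }\ell .
\end{equation}
For a map $a\colon\Z^n\to E$ we define
\[ G_a(x):=\sum_{v\in\Z^n}\psi(x-v)\,a(v). \]
Let $W:=\{-1,0,1,2\}^n$, and for $b\in E^W$ let
\[ \Gamma_b(x):=\sum_{u\in W}\psi(x-u)\,b_u . \]
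These are our local models. Indeed, for $v\in\Z^n$ and $x$ in a neighborhood of $[0,1]^n$ we have
\begin{equation}\label{eq:local}
G_a(v+x)=\Gamma_b(x),\qquad\text{where } b_u=a(v+u).
\end{equation}

\begin{definition}
An \emph{alphabet} is a nonempty finite set $A\subset E$ with the following property: whenever $b\in A^W$ and $x\in[0,1]^n$ satisfy $\Gamma_b(x)\in S$, we have
\begin{equation}\label{eq:generic}
d_x\Gamma_b(F_x)+T_{\Gamma_b(x)}S=E .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:generic}
If $A_0\subset E$ is finite and nonempty, then $A_0+e$ is an alphabet for almost every $e\in E$.
\end{lemma}

\begin{proof}
By \eqref{eq:affine}, adding $e$ to each entry of $b$ adds $e$ to $\Gamma_b$ near $[0,1]^n$. Condition \eqref{eq:generic} holds for the translate, along an open face $\Delta$ of the cube, if $e$ is a regular value of the map
\[ \Delta\times S\to E,\qquad (x,\sigma)\mapsto\sigma-\Gamma_b(x). \]
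There are finitely many $b\in A_0^W$ and finitely many faces, so the result follows from Sard's theorem.
\end{proof}

Suppose $A$ is an alphabet and $a\colon\Z^n\to A$ is any map. By \eqref{eq:local} and \eqref{eq:generic}, the set $G_a^{-1}(S)$ is a $p$-dimensional submanifold of $\R^n$ which is transverse to the grid. It is glued from a finite list of local models, following the instructions in $a$.

\begin{definition}\label{def:presentation}
Let $L$ be a connected $p$-manifold. A \emph{discrete presentation} of $L$ in the alphabet $A$ is a map $a\colon\Z^n\to A$, together with a connected component $Y$ of $G_a^{-1}(S)$, such that:
\begin{enumerate}[(DP1)]
\item $Y$ is diffeomorphic to $L$;
\item $G_a(Y)\subset S_0$;
\item $Y\subset(0,\infty)^n$, and each coordinate is an exhaustion of $Y$.
\end{enumerate}
\end{definition}

\subsection{Existence of discrete presentations}\label{subsec:existence}

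\begin{theorem}\label{thm:presentation}
There is an alphabet $A$ in which every connected $p$-manifold has a discrete presentation.
\end{theorem}

\begin{proof}
Let $R:=2\sqrt n+1$, and let $\eps>0$ be small. The constants implicit in $O(\eps)$ below depend only on $p$ and $\psi$, so $\eps$ can be chosen independently of the manifold. By Lemma~\ref{lem:generic}, there is an alphabet $A$ which comes within $\eps$ of every point of the compact set $\{|\xi|\leq R\}\times\Gr$.

Let $L$ be a connected $p$-manifold. By Lemma~\ref{lem:flat}, we can assume that $L\subset\R^n$ is $\eps$-flat and satisfies \eqref{eq:cone}. For $v\in\Z^n$ with $\dist(v,L)\leq R$, choose a point $y(v)\in L$ closest to $v$, and then choose $a(v)\in A$ within $\eps$ of
\[ \big(v-y(v),\,Q_{y(v)}\big). \]
For all other $v$, choose $a(v)\in A$ arbitrarily.

We first estimate $G_a$ near a point $x\in L$. Consider the affine map
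\[ \ell_x(z):=\big(Q_x(z-x),\,Q_x\big). \]
Only the lattice points with $|v-x|\leq R$ contribute to $G_a$ on the closed unit ball about $x$. For such a point, $y=y(v)$ satisfies $|v-y|\leq R$ and $|y-x|\leq2R$, and $v-y$ is normal to $L$ at $y$. So \eqref{eq:flat} gives $Q_y-Q_x=O(\eps)$ and
\[ (v-y)-Q_x(v-x)=(Q_y-Q_x)(v-y)+Q_x(x-y)=O(\eps). \]
In other words, $a(v)=\ell_x(v)+O(\eps)$. By \eqref{eq:affine}, we conclude that
\begin{equation}\label{eq:close}
\|G_a-\ell_x\|_{C^1}=O(\eps)\quad\text{on the closed unit ball about } x.
\end{equation}

Let $D_x$ be the closed unit disk in the normal space at $x$. For $\xi\in D_x$, write $G_a(x+\xi)=(\Xi(\xi),B(\xi))$. By \eqref{eq:close}, the projection $\Pi(B(\xi))$ is close to $Q_x$, so $Q_x$ is injective on its image. Hence $G_a(x+\xi)\in S$ if and only if $\xi$ is a zero of
\[ \xi\mapsto Q_x\,\Pi(B(\xi))\,\Xi(\xi). \]
This map takes values in the normal space at $x$, and it is within $O(\eps)$ of the identity of $D_x$ in the $C^1$ norm. By the contraction principle it has exactly one zero $\xi(x)$, which is nondegenerate and satisfies $\xi(x)=O(\eps)$. By the implicit function theorem, $\xi(x)$ is a smooth section of the normal bundle of $L$. We set
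\[ Y:=\{x+\xi(x) : x\in L\}. \]

Next we check that the open unit normal disks form a tubular neighborhood $U$ of $L$. Suppose $x+\xi=y+\eta$ with $\xi\in D_x$ and $\eta\in D_y$. Then $|x-y|\leq2$, and
\[ |x-y|^2=\langle\xi,Q_x(y-x)\rangle+\langle\eta,Q_y(x-y)\rangle\leq2\eps|x-y|^2 . \]
This forces $x=y$, so the map $(x,\xi)\mapsto x+\xi$ is injective on the unit disk bundle. It is also a local diffeomorphism there, because \eqref{eq:flat} bounds the second fundamental form of $L$ by $2\eps<1$.

It follows that $Y=G_a^{-1}(S)\cap U$ and that $Y$ is diffeomorphic to $L$. Moreover, $Y$ is closed in $\R^n$, since $L$ is closed and $\xi(x)$ is bounded. Being connected, open and closed in $G_a^{-1}(S)$, the set $Y$ is a connected component, and (DP1) holds. Condition (DP2) follows from \eqref{eq:close} and $\xi(x)=O(\eps)$. Condition (DP3) follows from \eqref{eq:cone} and $|\xi(x)|\leq1$.
\end{proof}

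We fix such an alphabet $A$ for the rest of the paper.

\section{The universal action}\label{sec:action}

This section carries out Step 2. The manifold $P$ will be a product of $2n+1$ three-manifolds, each equipped with a flow. We think of $n$ of them as \emph{clocks}, one for each coordinate of $\R^n$, and of the other $n+1$ as \emph{tapes}. Every tape carries a copy of the labelling $a$, and the clocks wind the tapes to the place where the relevant labels are written. A tape cannot be read while it is being wound. However, a clock winds only one tape at a time, so some tape is always available.

\subsection{Functions of one variable}

\begin{lemma}\label{lem:horseshoe}
Let $H$ be a finite dimensional vector space and let $\A$ be a finite set of smooth maps $[-1,1]\to H$. There are a closed $3$-manifold $\Sigma$, a nowhere vanishing vector field $X$ on $\Sigma$ with flow $\varphi_t$, and a smooth map $w\colon\Sigma\to H$ with the following property. Suppose $c\colon\R\to H$ is smooth and $c(i+\cdot)|_{[-1,1]}\in\A$ for all $i\in\Z$. Then there is a point $\sigma\in\Sigma$ such that $w(\varphi_t(\sigma))=c(t)$ for all $t$.
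\end{lemma}

\begin{proof}
Smale's horseshoe~\cite{Smale} is a diffeomorphism of $\Sph^2$ with a compact invariant set on which it is conjugate to the full shift on two symbols. Its $m$-th power is conjugate on this set to the full shift on $2^m$ symbols. Hence there are a diffeomorphism $f$ of $\Sph^2$ and disjoint compact sets $C_\alpha$, indexed by $\alpha\in\A$, such that for any sequence $(\alpha_i)_{i\in\Z}$ some point $x$ satisfies $f^i(x)\in C_{\alpha_i}$ for all $i$.

Choose smooth functions $\chi_\alpha$ on $\Sph^2$ which equal $1$ on $C_\alpha$ and vanish on the other sets. Choose a smooth function $\eta$, compactly supported in $(-1,1)$, with $\sum_i\eta(t-i)=1$. Let
\[ \Sigma:=\frac{\Sph^2\times\R}{(x,t+1)\sim(f(x),t)},\qquad X:=\partial_t,\qquad w[x,t]:=\sum_{i\in\Z}\sum_{\alpha\in\A}\chi_\alpha(f^i(x))\,(\eta\alpha)(t-i), \]
where $\eta\alpha$ is extended by zero. The sum is locally finite and respects the equivalence relation. Given $c$, put $\alpha_i:=c(i+\cdot)|_{[-1,1]}$, choose $x$ as above, and let $\sigma:=[x,0]$. Then $w(\varphi_t(\sigma))=\sum_i\eta(t-i)c(t)=c(t)$.
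\end{proof}

\subsection{Clocks}

For $j\in\{1,\dots,n\}$, $k\in\N$ and $v\in\N^n$, we define
\[ Z_j(k):=\sum_{0\leq i<k}2^{ni+j},\qquad Z(v):=\sum_{j=1}^nZ_j(v_j). \]
The exponents $ni+j$ are pairwise distinct, so $v$ can be recovered from the binary expansion of $Z(v)$. Thus $Z\colon\N^n\to\N$ is injective. We will write the labels near $v$ at position $Z(v)$ of each tape.

In the next lemma, $z_{j,r}$ is the distance that clock $j$ has wound tape $r$. The function $\mu_{j,r}$ signals that winding is in progress, and $d_{j,r}$ is a local coordinate on the grid.

\begin{lemma}\label{lem:clocks}
For each $j\in\{1,\dots,n\}$ there are a staircase $s_j$ and smooth functions $z_{j,r},d_{j,r},\mu_{j,r}\colon\R\to\R$, for $r\in\{0,\dots,n\}$, which vanish on $(-\infty,0]$ and satisfy:
\begin{enumerate}[(C1)]
\item on any interval $[i,i+1]$ with $i\in\Z$, each of $z_{j,r}'$, $d_{j,r}$ and $\mu_{j,r}$ is one of the five functions
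\[ 0,\quad 1,\quad\lambda(t-i),\quad1-\lambda(t-i),\quad\lambda'(t-i); \]
\item for each $t$, there is at most one $r$ with $\mu_{j,r}(t)\neq0$;
\item if $\mu_{j,r}(t)\neq1$, then $d_{j,r}(t)\in[0,1]$ and there is a $k\in\N$ such that
\[ z_{j,r}(t)=Z_j(k)\qquad\text{and}\qquad s_j(t)=k+d_{j,r}(t). \]
\end{enumerate}
\end{lemma}

\begin{proof}
We fix $j$ and drop it from the notation. A \emph{slot} is an interval $[i,i+1]$ with $i\in\N$. A function \emph{rises} in this slot if it changes by adding $\lambda(t-i)$, and \emph{falls} if it changes by subtracting $\lambda(t-i)$. All functions start at zero, and they are constant in each slot unless we say otherwise.

We group the slots into consecutive finite stages, numbered by $k\in\N$. In the first slot of stage $k$, the function $s$ and all the $d_r$ rise. The rest of the stage consists of one block of slots for each $r=0,\dots,n$, taken in order. Block $r$ consists of:
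\begin{itemize}
\item one slot in which $\mu_r$ rises;
\item $2^{nk+j}$ slots in each of which $z_r$ rises, and in the first of which $d_r$ falls;
\item one slot in which $\mu_r$ falls.
\end{itemize}
The resulting functions are smooth, $s$ is a staircase, and (C1) and (C2) hold by construction.

By induction, at the start of stage $k$ we have $s=k$, $d_r=0$ and $z_r=Z_j(k)$. So (C3) holds, with the integer $k$, until $z_r$ starts to rise. During the slots in which $z_r$ rises we have $\mu_r=1$, and there is nothing to check. After these slots, and for the rest of the stage, we have $s=k+1$, $d_r=0$ and $z_r=Z_j(k+1)$. So (C3) holds with the integer $k+1$.
\end{proof}

From here on, $s(y):=(s_1(y_1),\dots,s_n(y_n))$ refers to these staircases.

\subsection{Construction of the action}

\begin{theorem}\label{thm:action}
There are a closed manifold $P$ of dimension $6n+3$, a locally free action of $\R^n$ on $P$, and a smooth map $g\colon P\to E$ with the following property. For every $a\colon\Z^n\to A$ there is an orbit map $o\colon\R^n\to P$ which is an embedding and satisfies
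\[ g\circ o=G_a\circ s. \]
\end{theorem}

\begin{proof}
\emph{The clocks.} Consider the $n$ functions
\[ c_j:=\big(\lambda,\ (z'_{j,r},\,d_{j,r},\,\mu_{j,r})_{0\leq r\leq n}\big)\colon\R\to\R^{3n+4}. \]
By (C1), the restrictions $c_j(i+\cdot)|_{[-1,1]}$ form a finite set. Lemma~\ref{lem:horseshoe} gives a closed $3$-manifold $\Sigma$ with a vector field $X$ and flow $\varphi$, smooth functions $\kappa,\beta_r,d_r,\mu_r$ on $\Sigma$, and points $\sigma_1,\dots,\sigma_n\in\Sigma$ such that
\[ (\kappa,\beta_r,d_r,\mu_r)\big(\varphi_t(\sigma_j)\big)=(\lambda,z'_{j,r},d_{j,r},\mu_{j,r})(t). \]

\emph{The tapes.} We extend any sequence $b\colon\Z\to A^W$ to a smooth map $b\colon\R\to E^W$ by
\[ b(i+t):=(1-\lambda(t))\,b(i)+\lambda(t)\,b(i+1),\qquad t\in[0,1]. \]
As $b$ and $i$ vary, the restrictions $b(i+\cdot)|_{[-1,1]}$ again form a finite set. Lemma~\ref{lem:horseshoe} gives a closed $3$-manifold $\Sigma'$ with a vector field $X'$ and flow $\varphi'$, and a smooth map $\mathbf b\colon\Sigma'\to E^W$, such that every extended sequence is the restriction of $\mathbf b$ to a trajectory.

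\emph{The action.} Let $P:=\Sigma^n\times(\Sigma')^{n+1}$, with points written $(\zeta_1,\dots,\zeta_n,\tau_0,\dots,\tau_n)$. Let $X_j$ and $X'_r$ denote the copies of $X$ and $X'$ on the various factors, and put
\[ \widehat X_j:=X_j+\sum_{r=0}^n\beta_r(\zeta_j)\,X'_r,\qquad j=1,\dots,n. \]
These vector fields are linearly independent at every point. They commute, because the fields $X_j$ and $X'_r$ commute and the coefficients of $\widehat X_j$ depend only on $\zeta_j$. Since $P$ is closed, they generate a locally free action of $\R^n$.

\emph{The map $g$.} We define smooth functions on $P$ by
\[ m_r:=\prod_{j=1}^n\big(1-\mu_r(\zeta_j)\big),\qquad w_r:=m_r\prod_{r'<r}(1-m_{r'}), \]
and we set
\begin{equation}\label{eq:g}
g:=\sum_{r=0}^n w_r\,\Gamma_{\mathbf b(\tau_r)}\big(d_r(\zeta_1),\dots,d_r(\zeta_n)\big).
\end{equation}

\emph{The orbit of a labelling.} Let $a\colon\Z^n\to A$ be given. Since $Z$ is injective, there is a sequence $b\colon\Z\to A^W$ with
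\[ b(Z(v))=\big(a(v+u)\big)_{u\in W}\qquad\text{for all } v\in\N^n. \]
Choose $\tau\in\Sigma'$ such that $\mathbf b(\varphi'_t(\tau))=b(t)$ for all $t$. We define $o\colon\R^n\to P$ by
\[ \zeta_j=\varphi_{y_j}(\sigma_j),\qquad \tau_r=\varphi'_{h_r(y)}(\tau),\qquad\text{where } h_r(y):=\sum_{j=1}^n z_{j,r}(y_j). \]
Since $\beta_r(\varphi_t(\sigma_j))=z'_{j,r}(t)$, we have $\partial o/\partial y_j=\widehat X_j\circ o$. Therefore $o$ is an orbit map.

To see that $o$ is an embedding, it suffices to check that each trajectory $t\mapsto\varphi_t(\sigma_j)$ is one. Suppose $\varphi_{t_i}(\sigma_j)\to\varphi_t(\sigma_j)$. Applying $\kappa\circ\varphi_{1/2-t}$, we get $\lambda(t_i-t+\frac12)\to\lambda(\frac12)$. This implies $t_i\to t$, as required.

It remains to evaluate \eqref{eq:g} at $o(y)$. By (C2), each of the $n$ clocks has $\mu_{j,r}(y_j)\neq0$ for at most one of the $n+1$ values of $r$. Hence $m_r=1$ for some $r$, and
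\[ \sum_{r=0}^n w_r=1-\prod_{r=0}^n(1-m_r)=1. \]
Now suppose that $w_r\neq0$. Then $\mu_{j,r}(y_j)\neq1$ for every $j$. Put $x:=(d_{1,r}(y_1),\dots,d_{n,r}(y_n))$. By (C3), we have $x\in[0,1]^n$, and there is a $v\in\N^n$ such that
\[ h_r(y)=Z(v)\qquad\text{and}\qquad s(y)=v+x. \]
Consequently $\mathbf b(\tau_r)=(a(v+u))_{u\in W}$, and \eqref{eq:local} gives
\[ \Gamma_{\mathbf b(\tau_r)}(x)=G_a(v+x)=G_a(s(y)). \]
So every term of \eqref{eq:g} with a nonzero weight has the same value $G_a(s(y))$. Since the weights sum to one, $g(o(y))=G_a(s(y))$.
\end{proof}

\section{The universal foliation}\label{sec:foliation}

Let $P$ and $g$ be as in Theorem~\ref{thm:action}. For $z\in P$, let $\partial g(z)\colon\R^n\to E$ be the derivative of $g$ along the action. Thus $z\mapsto(g(z),\partial g(z))$ is a continuous map from $P$ to $E\times\Hom(\R^n,E)$. We call a pair $(e,T)$ in this space \emph{transverse} if $e\in S$ and $T(\R^n)+T_eS=E$. Let
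\[ V:=\{z\in P : (g(z),\partial g(z))\text{ is transverse}\}. \]
This is an open subset of $g^{-1}(S)$ along which $g$ is transverse to $S$. Hence $V$ is a submanifold of $P$ of codimension $n-p$. By its definition it is transverse to the orbits, so it carries a foliation $\F_V$ of dimension $p$ and codimension $5n+3$.

\begin{proposition}\label{prop:leaves}
There is a compact set $K\subset V$ such that every connected $p$-manifold is diffeomorphic to a leaf of $\F_V$ which is contained in $K$, is embedded, and has trivial holonomy.
\end{proposition}

\begin{proof}
For $t\in[0,1]^n$, write $\lambda(t):=(\lambda(t_1),\dots,\lambda(t_n))$. Let $J$ be the set of all pairs
\begin{equation}\label{eq:jets}
\Big(\Gamma_b(\lambda(t)),\ d_{\lambda(t)}\Gamma_b\circ\diag\big(\lambda'(t_1),\dots,\lambda'(t_n)\big)\Big),
\end{equation}
where $b\in A^W$ and $t\in[0,1]^n$ satisfy $\Gamma_b(\lambda(t))\in S_0$. The set $J$ is compact, because $A^W$ is finite and $S_0$ is compact. We have $\lambda'(t_j)>0$ whenever $\lambda(t_j)\notin\Z$, so the image of the diagonal matrix in \eqref{eq:jets} contains $F_{\lambda(t)}$. By \eqref{eq:generic}, every element of $J$ is transverse. Therefore
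\[ K:=\{z\in P : (g(z),\partial g(z))\in J\} \]
is a compact subset of $V$.

Let $L$ be a connected $p$-manifold. Theorem~\ref{thm:presentation} gives a discrete presentation $(a,Y)$ of $L$, and Theorem~\ref{thm:action} gives an orbit map $o$ with $g\circ o=G_a\circ s$. Put $Y':=s^{-1}(Y)$. Since $Y$ is transverse to the grid, Lemma~\ref{lem:stretch} together with (DP1) and (DP3) shows that $Y'$ is diffeomorphic to $L$. Since $Y$ is open and closed in $G_a^{-1}(S)$, the set $Y'$ is open and closed in $(g\circ o)^{-1}(S)$.

We claim that $o(Y')\subset K$. Let $y\in Y'$. As each $s_j$ is a staircase, there are $v\in\N^n$ and $t\in[0,1]^n$ with
\[ s(y)=v+\lambda(t)\qquad\text{and}\qquad s_j'(y_j)=\lambda'(t_j)\quad\text{for all } j. \]
Here we can take $t_j=0$ if $s_j$ is pausing at $y_j$. By \eqref{eq:local} and the chain rule, the value and derivative of $G_a\circ s$ at $y$ form a pair of the form \eqref{eq:jets}. The value lies in $S_0$ by (DP2), so this pair belongs to $J$. This proves the claim.

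In particular, $Y'\subset o^{-1}(V)\subset(g\circ o)^{-1}(S)$, and so $Y'$ is a connected component of $o^{-1}(V)$. By Lemma~\ref{lem:restriction}, $o(Y')$ is the desired leaf.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
For every $p\geq 1$ there is a closed manifold $M$ with a $C^\infty$ foliation $\F$, of dimension $p$ and codimension $10p+9$, such that every connected $p$-manifold is diffeomorphic to a leaf of $\F$. The leaf can be taken to be embedded and to have trivial holonomy.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:closing} to the foliation $\F_V$ and the compact set $K$ of Proposition~\ref{prop:leaves}. The resulting foliation has codimension $5n+4=10p+9$.
\end{proof}

\section{Applications and examples}\label{sec:examples}

\subsection{Particular leaves}

\begin{example}[Non-leaves of codimension one]
The manifolds constructed in~\cite{Ghys,INTT,MS} are all leaves in higher codimension. So are the smooth manifolds underlying the examples of~\cite{AH,Zeghib}. There is no conflict with the results on quasi-isometry types, since our construction supplies its own metric.
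\end{example}

\begin{example}[Exotic $\R^4$]
Taking $p=4$, we get one foliation of a closed $53$-manifold in which every smooth structure on $\R^4$ occurs as a leaf.
\end{example}

\begin{example}[Compact leaves]
Every closed connected $p$-manifold $L$ occurs in $(M,\F)$ as a leaf with trivial holonomy. By the Reeb stability theorem, this leaf has a saturated neighborhood which is foliated as a product. So for each such $L$, the leaves diffeomorphic to $L$ fill a set with nonempty interior.
\end{example}

\subsection{Poisson manifolds}

In a closed stable b-symplectic manifold, the class studied in~\cite{V}, the symplectic leaves fall into finitely many diffeomorphism types. Our theorem shows how far a general closed Poisson manifold can be from this situation.

\begin{corollary}
For every $p\geq1$ there is a closed Poisson manifold of dimension $12p+9$ such that, for every connected $p$-manifold $L$, the cotangent bundle $T^*L$ is symplectomorphic to one of its symplectic leaves.
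\end{corollary}

\begin{proof}
Let $(M,\F)$ be as in Theorem~\ref{thm:main}. The dual $T^*\F$ of the tangent bundle of $\F$ has a canonical Poisson structure $\pi$, whose symplectic leaves are the cotangent bundles of the leaves of $\F$. We regard $T^*\F$ as a dense open subset of the real projective bundle $\mathbb P(T^*\F\oplus\R)$, which is a closed manifold of dimension $12p+9$.

Take a foliated chart $U$ with leafwise coordinates $x_1,\dots,x_p$, and let $\xi_1,\dots,\xi_p$ be the dual fiber coordinates. Over $U$ we have
\[ \pi=\sum_{i=1}^p\frac{\partial}{\partial\xi_i}\wedge\frac{\partial}{\partial x_i}, \]
and the projective bundle is $U\times\R\mathbb P^p$. Each $\partial/\partial\xi_i$ extends to a vector field on $\R\mathbb P^p$ which vanishes on the hyperplane at infinity. Hence $\pi$ extends to a smooth bivector which vanishes at infinity, and the extension is Poisson by density. No symplectic leaf can cross the zero set of a Poisson bivector, so the leaves of $T^*\F$ remain leaves.
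\end{proof}

\subsection{The least codimension}

Let $q(p)$ be the smallest codimension in which every connected $p$-manifold is a leaf of some smooth foliation of a closed manifold. By taking products with circles, every larger codimension works as well. Combining Theorem~\ref{thm:main} with the examples of Ghys~\cite{Ghys}, we obtain
\[ 2\leq q(p)\leq10p+9\qquad\text{for } p\geq3. \]
We have not tried to optimize the upper bound. Our argument does not decide whether $q(p)=2$, or even whether $q(p)$ is bounded independently of $p$. It also says nothing about real analytic foliations.

\end{document}
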